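\documentclass[11pt]{amsart}
\usepackage{amsmath,enumerate,amsthm,amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}
\title{The growth of Bass numbers and Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 13H10, 13D02; Secondary 13A35, 13D07}
\keywords{Bass number, Betti number, Gorenstein ring, injective module, Frobenius map}

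\begin{abstract}
We prove that the Bass numbers of a commutative Noetherian local ring tend to infinity unless the ring is Gorenstein. This answers a question of Huneke. When the residue field has characteristic two, we show that the growth is exponential, and that the Betti numbers of every finitely generated module are either bounded by a polynomial or grow exponentially. The latter result answers a question of Avramov in that characteristic. We also characterize Gorenstein rings by the boundedness of the derived functors of a high power of Frobenius applied to the injective hull of the residue field.
\end{abstract}


\maketitle

\section{Introduction}

Let $(R,m,k)$ be a commutative Noetherian local ring of embedding dimension $e$ and codepth $c=e-\depth R$, and let $E$ be the injective hull of $k$. The {\it Betti numbers} of an $R$-module $M$ are $\beta_i(M):=\dim_k\Tor_i^R(k,M)$, and the {\it Bass numbers} of $R$ are
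$$\mu^i(R):=\dim_k\Ext^i_R(k,R)=\beta_i(E).$$
By a theorem of Bass \cite{B}, $R$ is Gorenstein precisely when $\mu^i(R)=0$ for $i\gg0$. In prime characteristic there are similar criteria with $k$ replaced by $R^f$, the ring $R$ viewed as a module through the Frobenius map $f$. For example, extending a result of Goto \cite{G}, Marley \cite{M} shows that $R$ is Gorenstein if $R^f\otimes_RE\cong E$ and $\Tor_i^R(R^f,E)=0$ for $1\le i\le \depth R$.

Such criteria do not tell us how large these Tor modules must be when $R$ is not Gorenstein. Huneke asked whether the Bass numbers must then be unbounded, and whether they must in fact grow exponentially (see \cite{SW}, \cite{JL}, \cite{CSV}). Affirmative answers are known for special classes of rings, among them Golod rings, nontrivial fiber products, rings with $m^3=0$ (\cite{JL}, \cite{CSV}), and rings of codepth at most three \cite{Av3}. As far as we know, even unboundedness was open for Artinian rings. In Section 3 we settle the first question for all local rings (Theorem \ref{bounded}):

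\begin{thm} Let $R$ be a local ring. The following are equivalent:
\begin{enumerate}[(a)]
\item $R$ is Gorenstein;
\item $\mu^i(R)$ does not tend to infinity with $i$.
\end{enumerate}
If $R$ is $F$-finite of characteristic $p$ and $s\ge1$ satisfies $p^s>c$, they are also equivalent to:
\begin{enumerate}
\item[(c)] the lengths of the modules $\Tor_i^R(R^{f^s},E)$ are bounded for $i\gg0$.
\end{enumerate}
\end{thm}

\noindent The same proof shows that the Betti numbers of a nonfree semidualizing module tend to infinity (Corollary \ref{semidual}).

Huneke's second question is closely related to a basic problem on infinite free resolutions. Avramov \cite[\S\S4.2--4.3]{Av2} asked whether the Betti numbers of a finitely generated module can grow faster than every polynomial without growing exponentially. He also asked whether polynomial growth always has degree less than $c$. The expected answers are known for the module $k$ and over special rings, such as complete intersections and Golod rings (see \cite{Av1}, \cite{Av2}). In Section 4 we answer these questions, and Huneke's, for every local ring of residue characteristic two, including those of mixed characteristic (Theorem \ref{two}):

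\begin{thm} Let $R$ be a local ring whose residue field has characteristic two. There is a real number $\gamma>1$, depending only on $R$, such that the following hold:
\begin{enumerate}[(a)]
\item If $R$ is not Gorenstein then $\mu^i(R)\ge\gamma^i$ for all $i\gg0$.
\item If $M$ is a finitely generated $R$-module then either $\beta_i(M)=O(i^{c-1})$, or $\beta_i(M)\ge\gamma^i$ for all $i\gg0$.
\end{enumerate}
\end{thm}

\noindent The characteristic enters through the Frobenius map, which in this case vanishes in positive degrees on a suitable model of the Koszul complex. We have not been able to prove Theorem 1.2 in other characteristics. We do show, by a separate argument, that part (a) holds for Cohen-Macaulay graded domains over any field (Proposition \ref{graded}).

Both theorems are proved over a finite-dimensional DG algebra which replaces $R$. This standard reduction and a few other preliminary facts are collected in Section 2.

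\section{Some properties of Betti numbers and DG modules}

We keep the notation $R$, $m$, $k$, $E$, $e$, $c$ of the introduction, and let $K$ be the Koszul complex on a minimal generating set of $m$. Gradings are homological, unadorned tensor products are over $k$, and $(-)^*$ is the graded $k$-dual. We refer to \cite{Av2} and \cite{NS} for background on DG algebras and DG modules.

The first lemma is essentially known (compare \cite{Ra} and \cite{AHS}).

\begin{lemma}\label{ratio} There is an integer $\ell\ge1$, depending only on $R$, such that $\beta_{i+1}(M)\le \ell\,\beta_i(M)$ for every $R$-module $M$ with finite Betti numbers and every $i\ge e$.
\end{lemma}
\begin{proof} As $H(K)$ has finite length, $\varinjlim_n\Ext^0_R(R/m^n,K)\cong H_0(K)=k$. Hence, for some $n$ the surjection $R/m^n\to k$ factors through $K$ in the derived category of $R$. For $i\ge e$ the induced map $\Tor_{i+1}^R(R/m^n,M)\to\Tor^R_{i+1}(k,M)$ therefore factors through $H_{i+1}(K\otimes_RM)=0$. Thus $\Tor_{i+1}^R(k,M)$ embeds in $\Tor^R_i(m/m^n,M)$, and we may take $\ell=\length R/m^n$.
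\end{proof}

Let $A$ be a finite-dimensional graded-commutative DG $k$-algebra with $A_i=0$ for $i<0$ and $A_0=H_0(A)=k$. Put $A_+=A_{>0}$. We call a DG $A$-module {\it finite} if it is finite-dimensional over $k$. We call a DG module $G$ {\it minimal with basis $V$} if $G=A\otimes V$ as a graded module, $V$ is bounded below and finite-dimensional in each degree, and $\partial G\subseteq A_+G$. In this case $G_{<N}:=A\otimes V_{<N}$ is a DG submodule for each $N$, so $G$ is semifree. We set $G_{\ge N}=G/G_{<N}$. The tensor product over $A$ of minimal modules with bases $V$ and $V'$ is minimal with basis $V\otimes V'$.

Every DG module $M$ with finite-dimensional homology has a {\it minimal resolution}, that is, a quasi-isomorphism $G\to M$ with $G$ minimal. If $V$ is the basis of $G$ then
$$\beta_i^A(M):=\dim_k\Tor_i^A(k,M)=\dim_kV_i.$$
A soft truncation of $G$ is a finite DG module quasi-isomorphic to $M$.

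We write $V(t)=\sum_i(\dim_kV_i)t^i$, and $h(L)=\sum_i(\dim_kH_i(L))t^i$ for a complex $L$. The symbol $\preceq$ denotes coefficientwise inequality. Suppose $G$ is minimal with basis $V$, and $L$ is a DG module which is bounded below and finite-dimensional in each degree. Filtering $G$ by the $G_{<N}$ gives
\begin{equation}\label{filter}
h(G\otimes_AL)\preceq V(t)\,h(L).
\end{equation}

Recall that a finitely generated $R$-module $M$ is {\it semidualizing} if the natural map $R\to\RHom_R(M,M)$ is a quasi-isomorphism. The following reduction goes back to Avramov (see \cite{Av1}, \cite{NS}).

\begin{prop}\label{model} There is a DG algebra $A$ as above with the following properties:
\begin{enumerate}[(a)]
\item $A_i=0$ for $i>c$. If $k$ has characteristic two then $a^2=0$ for all $a\in A_+$.
\item $\beta_i^A(A^*)=\mu^{i+e}(R)$ for all $i$, and $\RHom_A(A^*,A^*)\simeq A$.
\item For each finitely generated $R$-module $M$ there is a finite DG $A$-module $\widetilde M$ with the same Betti numbers. If $M$ is semidualizing then $\RHom_A(\widetilde M,\widetilde M)\simeq A$.
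\end{enumerate}
\end{prop}
\begin{proof} We may assume $R$ is complete, so that $R=S/I$ with $S$ regular of dimension $e$. Let $K^S$ be the Koszul resolution of $k$ over $S$. Let $T$ be a Tate resolution \cite{T} of $R$ over $S$. It is obtained from $S$ by adjoining exterior variables in odd positive degrees and divided power variables in even positive degrees, finitely many in each degree. Setting $B=k\otimes_ST$, we have quasi-isomorphisms of DG algebras
$$K=K^S\otimes_SR\longleftarrow K^S\otimes_ST\longrightarrow B\longrightarrow A:=B/(B_{>c}+\partial B_{c+1}).$$
For the last one, note that $H_i(K)=0$ for $i>c$. In characteristic two, $B$ is commutative and squaring is additive. Exterior variables have square zero, and $(x^{(i)})^2=\binom{2i}{i}x^{(2i)}=0$ for a divided power variable $x$ and $i\ge1$. This proves (a).

The quasi-isomorphisms induce an equivalence between the derived categories of $K$ and $A$. It sends $K$ to $A$ and $k$ to $k$, and is compatible with homology, derived tensor products and $\RHom$. Since $K\cong\Sigma^e\Hom_R(K,R)$ as DG $K$-modules, we get
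$$\Tor_i^A(k,A^*)^*\cong\Ext_A^i(k,A)\cong\Ext^i_K(k,K)\cong\Ext_R^{i+e}(k,R).$$
Also, $\RHom_A(A^*,A^*)\simeq A^{**}\cong A$ by adjointness. This proves (b).

For (c), let $\widetilde M$ be a finite DG module corresponding to $K\otimes_RM$. The assertions follow from the isomorphisms $k\otimes_K^{\mathrm L}(K\otimes_RM)\simeq k\otimes^{\mathrm L}_RM$ and $\RHom_K(K\otimes_RM,K\otimes_RM)\simeq K\otimes_R\RHom_R(M,M)$.
\end{proof}

For the rest of the paper, $A$ is the DG algebra of Proposition \ref{model}.

\section{Rings with bounded Bass numbers}

The idea of the proof of Theorem 1.1 is easiest to describe when $R$ is Artinian. If infinitely many Bass numbers are small, then infinitely many cosyzygies of $R$ lie in a single algebraic family of modules. Semicontinuity bounds the Betti numbers of late cosyzygies by those of a fixed early one. But all of these Betti numbers can be computed, and the bound fails unless $R$ is Gorenstein.

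We begin with the semicontinuity statement. Varieties of DG modules over $A$ were used by Nasseh and Sather-Wagstaff \cite{NS} to prove that a local ring has only finitely many semidualizing modules.

\begin{lemma}\label{generic} Let $\Lambda$ be an infinite set and $\{M_N\}_{N\in\Lambda}$ a family of finite DG $A$-modules of bounded dimension, all concentrated in one finite range of degrees. Then there exists $N_0\in\Lambda$ with the following property: for each integer $n$, the inequality $\beta_n^A(M_N)\le\beta^A_n(M_{N_0})$ holds for infinitely many $N\in\Lambda$.
\end{lemma}
\begin{proof} Shrinking $\Lambda$, we may assume all the $M_N$ have the same underlying graded vector space $W$. The DG $A$-module structures on $W$ form a subset $\mathcal X$ of the finite-dimensional vector space $\End_k(W)\times\Hom_k(A\otimes W,W)$. With the induced Zariski topology, $\mathcal X$ is a Noetherian space.

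Let $F$ be a minimal resolution of $k$, with basis $Y$. For $M\in\mathcal X$, the complex $F\otimes_AM$ has underlying graded space $Y\otimes W$, which is finite-dimensional in each degree. The entries of its differentials are linear functions of the point $M$. Hence the sets $\{M\in\mathcal X\mid\beta_n^A(M)>b\}$ are closed.

Choose a closed subset $\mathcal Y\subseteq\mathcal X$ which is minimal among those containing $M_N$ for infinitely many indices $N$, and choose $N_0$ with $M_{N_0}\in\mathcal Y$. For each $n$, the set of $M\in\mathcal Y$ with $\beta_n^A(M)>\beta_n^A(M_{N_0})$ is a proper closed subset of $\mathcal Y$. It therefore contains $M_N$ for only finitely many $N$.
\end{proof}

The next lemma constructs the cosyzygies and computes their Betti numbers. This is where commutativity is used.

\begin{lemma}\label{cosyz} Let $M$ be a finite DG $A$-module concentrated in degrees $0,\dots,b$ such that $\RHom_A(M,M)\simeq A$, and set $v_i=\beta_i^A(M)$. For each $N\ge1$ there is a finite DG module $M_N$, concentrated in degrees $0,\dots,b$, such that:
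\begin{enumerate}[(a)]
\item $\dim_kM_N\le(v_N+\dots+v_{N+b})\dim_kM$;
\item $\beta_n^A(M_N)=\sum_{i=0}^{N-1}v_{N-1-i}\,v_{n-i}$ for all $n\ne N-1,N$.
\end{enumerate}
\end{lemma}
\begin{proof} Let $G$ be a minimal resolution of $M$, with basis $V$. Note that $V_i=0$ for $i<0$. Put $L=\Hom_A(G_{\ge N},M)$ and $J=\Hom_A(G_{<N},M)$. We have an exact sequence of DG modules
\begin{equation}\label{ses}
0\longrightarrow L\longrightarrow \Hom_A(G,M)\longrightarrow J\longrightarrow0
\end{equation}
whose middle term is quasi-isomorphic to $A$. As $J_d=0$ for $d\le -N$, it follows that $H_d(L)=0$ for $d<-N$.

Let $M_N$ be the DG submodule of $\Sigma^NL$ consisting of the cycles of degree zero and everything of positive degree. Then $M_N\to\Sigma^NL$ is a quasi-isomorphism. Since
$$(\Sigma^NL)_d=\bigoplus_{i\ge0}\Hom_k(V_{N+i},M_{d+i}),$$
the module $M_N$ is concentrated in degrees $0,\dots,b$ and satisfies (a).

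The DG module $\Hom_A(G_{<N},A)$ is minimal with basis $(V_{<N})^*$, and $J\cong\Hom_A(G_{<N},A)\otimes_AM$. Hence $\Hom_A(G_{<N},A)\otimes_AG$ is a minimal resolution of $J$, and
$$\beta^A_d(J)=\sum_{l=0}^{N-1}v_l\,v_{d+l}.$$
Since $\Tor^A(k,A)$ is concentrated in degree zero, (\ref{ses}) gives $\beta_d^A(L)=\beta_{d+1}^A(J)$ for $d\ne-1,0$. Taking $d=n-N$ and $l=N-1-i$, we obtain (b).
\end{proof}

\begin{prop}\label{infty} Let $M$ be a finite DG $A$-module with $\RHom_A(M,M)\simeq A$, and set $v_i=\beta^A_i(M)$. Suppose $v_{i+1}\le\ell v_i$ for all $i\gg0$. Then either $v_i=0$ for all $i\gg0$, or $v_i$ tends to infinity.
\end{prop}
\begin{proof} After a shift, we may assume $M$ is concentrated in degrees $0,\dots,b$. Suppose neither conclusion holds. Choose $i_0\ge2$ such that $v_{i+1}\le\ell v_i$ for $i\ge i_0$. Since the sequence is not eventually zero, $v_i\ge1$ for all $i\ge i_0$. Since it does not tend to infinity, there are a constant $B$ and an infinite set $\Lambda$ of integers $N\ge i_0$ with $v_N\le B$. Thus
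\begin{equation}\label{small}
v_{N+i}\le\ell^iB\quad\text{for all $N\in\Lambda$ and $i\ge0$.}
\end{equation}
By Lemma \ref{cosyz}(a), the modules $M_N$ with $N\in\Lambda$ have bounded dimension. Let $N_0$ be given by Lemma \ref{generic}.

Fix $n>N_0$, and choose $N\in\Lambda$ with $N>n+i_0$ and $\beta_n^A(M_N)\le\beta_n^A(M_{N_0})$. Then $v_{N-1-i}\ge1$ for $0\le i\le n$, so Lemma \ref{cosyz}(b) yields
$$v_0+v_1+\dots+v_n\le\beta^A_n(M_N)\le\beta_n^A(M_{N_0})=\sum_{i=0}^{N_0-1}v_{N_0-1-i}\,v_{n-i}.$$
The two outer expressions do not involve $N$, and the inequality between them holds for every $n>N_0$. Take $n=N'+N_0-1$ and let $N'$ tend to infinity in $\Lambda$. The right side stays bounded by (\ref{small}), while the left side tends to infinity. This is a contradiction.
\end{proof}

To pass to the Frobenius map we use a theorem of Ballard, Iyengar, Lank, Mukhopadhyay and Pollitz \cite[Theorem 2.1]{BILMP}. Suppose $R$ has characteristic $p$, and let $K^{f^s}$ denote $K$ with scalars restricted along $f^s$. Their theorem says that if $p^s>c$, then $K^{f^s}$ is isomorphic to its homology in the derived category of $R$. In particular, $k$ is then a direct summand of $K^{f^s}$.

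\begin{thm}\label{bounded} Let $R$ be a local ring. The following are equivalent:
\begin{enumerate}[(a)]
\item $R$ is Gorenstein;
\item $\mu^i(R)$ does not tend to infinity with $i$.
\end{enumerate}
If $R$ is $F$-finite of characteristic $p$ and $s\ge1$ satisfies $p^s>c$, they are also equivalent to:
\begin{enumerate}
\item[(c)] the lengths of the modules $\Tor_i^R(R^{f^s},E)$ are bounded for $i\gg0$.
\end{enumerate}
\end{thm}
\begin{proof} Lemma \ref{ratio}, applied to $E$, and Proposition \ref{model}(b) show that $A^*$ satisfies the hypotheses of Proposition \ref{infty}. So the Bass numbers either are eventually zero or tend to infinity. Hence (a) and (b) are equivalent.

If $R$ is Gorenstein then $E$ has finite flat dimension, so (a) implies (c). Now assume (c). The lengths with respect to the two $R$-module structures on Tor differ by the finite factor $[k:k^{p^s}]$, so we may use the structure coming from $E$. The complex $K^{f^s}$ has $\binom el$ copies of $R^{f^s}$ in degree $l$, and $k$ is a direct summand of it in the derived category. Therefore
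$$\mu^i(R)\le\length\Tor_i^R(K^{f^s},E)\le\sum_{l=0}^e\binom el\length\Tor^R_{i-l}(R^{f^s},E),$$
and (b) follows.
\end{proof}

\begin{cor}\label{semidual} If $M$ is a nonfree semidualizing $R$-module then $\beta_i(M)$ tends to infinity.
\end{cor}
\begin{proof} If $M$ had finite projective dimension $n>0$, then $\Ext^n_R(M,M)\neq0$ by Nakayama's lemma. So the Betti numbers of $M$ are not eventually zero. Now apply Proposition \ref{infty} to $\widetilde M$, using Lemma \ref{ratio} and Proposition \ref{model}(c).
\end{proof}

\section{Rings of residue characteristic two}

Until the end of the proof of Theorem \ref{two}, we assume that $k$ has characteristic two and that $c\ge1$. (If $c=0$ then $R$ is regular and there is nothing to prove.) Thus there are no signs, $A$ is commutative, and the Frobenius map of $A$ is zero on $A_+$.

Our aim is to construct a minimal DG module $Q$ with finite-dimensional homology and a basis of polynomial growth, such that tensoring with $Q$ detects the rank of every finite minimal module up to a constant factor. It will come from a twisted tensor product.

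\begin{defn}{\rm A {\it twisting} is a pair $(\g,\tau)$ as follows. First, $\g$ is a finite-dimensional Lie algebra over $k$, in the ordinary sense, graded in negative degrees. We let $U=U(\g)$ be its ordinary enveloping algebra; no relation is imposed on the squares of elements of odd degree. Second, $\tau\in A_+\otimes\g$ is an element of degree $-1$ such that $(\partial\otimes1)(\tau)+\tau^2=0$ in $A\otimes U$.}
\end{defn}

Given a twisting, a finite DG $A$-module $M$, and a graded $\g$-module $W$, let $M\otimes^\tau W$ be the DG $A$-module $M\otimes W$ with differential $\partial\otimes1+\tau$. When $W$ and $W'$ are finite-dimensional in each degree, the usual actions of $\g$ on duals and tensor products give
$$(M\otimes^\tau W)^*\cong M^*\otimes^\tau W^*,\qquad (M\otimes^\tau W)\otimes_A(A\otimes^\tau W')\cong M\otimes^\tau(W\otimes W').$$
We let $\g$ act on $U$ by left multiplication and set $P_\g=A\otimes^\tau U^*$. This is a minimal module with basis $U^*$. If a homogeneous basis of $\g$ has degrees $-d_1,\dots,-d_r$, then by the Poincar\'e-Birkhoff-Witt (PBW) theorem
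$$u_\g(t):=U^*(t)=\prod_{i=1}^r(1-t^{d_i})^{-1}.$$
If $(\g,\tau)$ and $(\n,\sigma)$ are twistings, then so is $(\g\times\n,\tau+\sigma)$. Moreover, $P_{\g\times\n}\cong P_\g\otimes_AP_\n$ and $u_{\g\times\n}=u_\g u_\n$.

The vanishing of Frobenius on $A_+$ provides a large supply of twistings:

\begin{lemma}\label{absorb} Let $X$ be a finite minimal DG module with basis $V$. Then there is a twisting $(\n,\sigma)$ such that $X\otimes_AP_\n\cong V\otimes P_\n$, a direct sum of shifts of $P_\n$.
\end{lemma}
\begin{proof} Let $\n\subseteq\End_k(V)$ be the Lie algebra spanned by the endomorphisms of negative degree. The differential of $X$ is $\partial\otimes1+\sigma$ for some $\sigma=\sum_i a_i\otimes\xi_i\in A_+\otimes\n$, and $(\partial\otimes1)(\sigma)+\sigma^2=0$ in $A\otimes\End_k(V)$. Since $a_i^2=0$, we have
$$\sigma^2=\sum_{i<l}a_ia_l\otimes[\xi_i,\xi_l],$$
whether the square is computed in $A\otimes\End_k(V)$ or in $A\otimes U(\n)$. Hence $(\n,\sigma)$ is a twisting, and $X=A\otimes^\sigma V$.

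Write $U=U(\n)$. With the diagonal action, $V^*\otimes U$ is a free $U$-module on a basis of $V^*\otimes1$, as one sees using the PBW filtration. Dualizing, the $\n$-module $V\otimes U^*$ is isomorphic to the same tensor product with trivial action on $V$. Since $X\otimes_AP_\n\cong A\otimes^\sigma(V\otimes U^*)$, the result follows.
\end{proof}

The bound $j\le c$ in the next lemma is a version of the inequalities of Carlsson \cite{C} and of Avramov, Buchweitz, Iyengar and Miller \cite{ABIM}. It plays the role that finiteness of depth plays for homotopy Lie algebras in \cite{FHJLT}.

\begin{lemma}\label{order} Let $(\g,\tau)$ be a twisting and $r=\dim_k\g$.
\begin{enumerate}[(a)]
\item There are an integer $j=j(\g)$ with $0\le j\le\min\{r,c\}$ and a polynomial $\varphi_\g\in\mathbb Z[t]$ with $\varphi_\g(1)\ge1$ such that
$$h(P_\g)=(1-t)^j\varphi_\g(t)\,u_\g(t).$$
\item There are a minimal DG module $Q$, with basis $W$, and positive integers $b_1,\dots,b_{r-j}$ such that:
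\begin{enumerate}[(i)]
\item $W_i=0$ for $i<0$, and $\dim_kW_i=O(i^{c-1})$;
\item $H(Q)$ and $H(A^*\otimes_AQ)$ are finite-dimensional;
\item for every finite DG module $M$,
$$h(M\otimes_AP_\g)\preceq h(M\otimes_AQ)\prod_{i=1}^{r-j}(1-t^{b_i})^{-1}.$$
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof} Let $\xi_1,\dots,\xi_r$ be a homogeneous basis of $\g$. If $q$ is a large power of two then $\operatorname{ad}(\xi_i^q)=(\operatorname{ad}\xi_i)^q$ vanishes on $\g$ for degree reasons. So $Z=k[\xi_1^q,\dots,\xi_r^q]$ is central in $U$. By PBW, $Z$ is a polynomial ring and $U$ is a free $Z$-module of finite rank.

For a finite DG module $M$ put $D(M)=M\otimes^\tau U$, so that $D(M)^*\cong M^*\otimes_AP_\g$. Right multiplication makes $D(M)$ a DG right $U$-module, and $H(D(M))$ is finitely generated over $Z$. A composition series of $M$, whose factors are shifts of $k$, induces a finite filtration of $D(M)$ whose factors are shifts of $U$.

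Let $H=H(D(A^*))$. Its dual is $H(P_\g)$, which is nonzero since $H_0(P_\g)=k$. Using homogeneous generators of $H$ and the PBW filtration, we obtain a finitely generated graded module over the symmetric algebra of $\g$ with the same Hilbert function as $H$. Hence $h(P_\g)/u_\g$ is a polynomial with integer coefficients. Write it as $(1-t)^j\varphi_\g(t)$ with $\varphi_\g(1)\ne0$. It is positive on the interval $(0,1)$, so $\varphi_\g(1)\ge1$. The order of the pole of $h(P_\g)$ at $t=1$ shows that the Krull dimension of $H$ over $Z$ is $r-j$. In particular, $j\le r$. We prove that $j\le c$ at the end.

By prime avoidance, $Z$ has a homogeneous system of parameters
$$y_1,\dots,y_{r-j},x_1,\dots,x_j$$
such that $H/(\mathbf y)H$ is finite-dimensional. It is a regular sequence on $U$. Let $-b_i$ be the degree of $y_i$, and set
$$\overline U=U/(\mathbf y)U,\qquad W=\overline U^{\,*},\qquad Q=A\otimes^\tau W,\qquad \overline D(M)=M\otimes^\tau\overline U.$$
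Then $\overline D(M)=D(M)/(\mathbf y)D(M)$ and $\overline D(M)^*\cong M^*\otimes_AQ$. As $\overline U$ has dimension $j$ over $Z$, we have $\dim_kW_i=O(i^{j-1})$. Thus (i) will follow from $j\le c$. If $y$ is a non-zero-divisor on a DG $Z$-module $L$, then $H(L)/yH(L)$ embeds in $H(L/yL)$. Applying this to $D(M^*)$ and $y_1,\dots,y_{r-j}$ in turn gives (iii).

To prove (ii), let $z$ be a nonzero homogeneous element of $\Ann_ZH$. Then $D(A^*)[z^{-1}]$ is acyclic and has a finite filtration by shifts of $U[z^{-1}]$, so it is contractible over $U[z^{-1}]$. Write $\tau=\sum a_i\otimes\xi_i$. The complex $\Hom_U(D(A^*),U)$ is $A\otimes U$ with differential
$$a\otimes u\longmapsto \partial a\otimes u+\sum a_ia\otimes u\xi_i.$$
The anti-automorphism of $U$ which is the identity on $\g$ is also the identity on $Z$, and it identifies this complex with $D(A)$. Hence $D(A)[z^{-1}]$ is contractible over $Z[z^{-1}]$ as well. Reducing modulo $(\mathbf y)$, we see that $z$ acts nilpotently on the finitely generated $Z$-modules $H(\overline D(A^*))$ and $H(\overline D(A))$. These modules are also annihilated by $(\mathbf y)$, and $(\mathbf y)+\Ann_ZH$ has finite colength in $Z$. So they are finite-dimensional, and (ii) follows by taking duals.

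It remains to show that $j\le c$. For $0\le i\le j$ let $\Gamma_i$ be the tensor product over $Z$ of the complexes $Z\to Z[x_l^{-1}]$ for $1\le l\le i$, with $\Gamma_0=Z$. Set
$$T_i(M)=H(\Gamma_i\otimes_Z\overline D(M)).$$
The functors $T_i$ take short exact sequences to long exact sequences. They take quasi-isomorphisms to isomorphisms, because $Q$ is semifree. The projections $\Gamma_i\to\Gamma_{i-1}$ induce natural maps $T_i\to T_{i-1}$.

For $M=k$ these maps are zero. Indeed, $\overline D(k)=\overline U$ has zero differential and $x_1,\dots,x_i$ is regular on it, so $T_i(k)$ lies in \v Cech degree $i$, where $\Gamma_{i-1}$ is zero. For $M=A^*$ the maps are bijective, since $\overline D(A^*)[x_i^{-1}]$ is acyclic by (ii).

Now let $0\to M'\to M\to M''\to0$ be exact. If $T_i\to T_l$ is zero on $M''$ and $T_l\to T_n$ is zero on $M'$, then a diagram chase shows that $T_i\to T_n$ is zero on $M$. The soft truncations of $A^*$ form a filtration with $c+1$ factors, each quasi-isomorphic to a direct sum of shifts of $k$. So if $j\ge c+1$, the bijection $T_j(A^*)\to T_0(A^*)$ is zero. This is impossible, because $T_0(A^*)^*\cong H(Q)$ and $H_0(Q)=k$.
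\end{proof}

We now choose a twisting for which $j$ is as large as possible. The essential point is that the numbers $\varphi(1)$ are positive integers, and so cannot become arbitrarily small.

\begin{prop}\label{test} There are a minimal DG module $Q$ satisfying (i) and (ii) of Lemma \ref{order}(b) and a real number $\varepsilon>0$ such that
$$\dim_kH(X\otimes_AQ)\ge\varepsilon\dim_kV$$
for every finite minimal DG module $X$ with basis $V$.
\end{prop}
\begin{proof} Twistings exist (take $\g=0$), and $j(\g)\le c$ for all of them. Choose $(\g,\tau)$ with $j=j(\g)$ maximal, and let $Q$ and $b_1,\dots,b_{r-j}$ be as in Lemma \ref{order}. Given $X$, let $(\n,\sigma)$ be as in Lemma \ref{absorb}. Using that lemma, then (\ref{filter}), and then (iii), we get
\begin{align*}
V(t)\,h(P_{\g\times\n})&=h(X\otimes_AP_\g\otimes_AP_\n)\\
&\preceq u_\n(t)\,h(X\otimes_AP_\g)\\
&\preceq u_\n(t)\,h(X\otimes_AQ)\prod_{i=1}^{r-j}(1-t^{b_i})^{-1}.
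\end{align*}
Here $h(X\otimes_AQ)$ is a Laurent polynomial by (\ref{filter}) and (ii), and all the series converge for $0<t<1$. Apply Lemma \ref{order}(a) to $\g\times\n$. Since $j(\g\times\n)\le j$, we obtain for such $t$ that
$$V(t)\,(1-t)^j\varphi_{\g\times\n}(t)\prod_{i=1}^r(1-t^{d_i})^{-1}\le h(X\otimes_AQ)\prod_{i=1}^{r-j}(1-t^{b_i})^{-1}.$$
Multiply by $(1-t)^{r-j}$ and let $t$ tend to $1$. As $\varphi_{\g\times\n}(1)\ge1$, the desired inequality holds with $\varepsilon=(b_1\cdots b_{r-j})/(d_1\cdots d_r)$, which does not depend on $X$.
\end{proof}

Fix $Q$ and $\varepsilon$ as in Proposition \ref{test}, and fix $w\ge0$ such that $H_i(Q)=0$ for $i>w$. Let $\ell$ be as in Lemma \ref{ratio}. Applying the proposition to segments of a resolution gives the following estimate.

\begin{lemma}\label{window} There is a constant $C>0$, depending only on $R$, with the following property. Let $M$ be a finite DG module, $v_i=\beta_i^A(M)$, and $h_i=\dim_kH_i(M\otimes_AQ)$. If $v_{i+1}\le\ell v_i$ for all $i\ge n_0$, then
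$$\sum_{i=n}^{N-1}v_i\le C\Big(v_n+v_N+\sum_{i=n}^{N+w}h_i\Big)\quad\text{for all }N>n\ge n_0.$$
\end{lemma}
\begin{proof} Let $G$ be a minimal resolution of $M$, let $X=G_{<N}/G_{<n}$, and put $\kappa=\dim_kH(Q)$. Note that $G\otimes_AQ\simeq M\otimes_AQ$. By (\ref{filter}), $H_i(X\otimes_AQ)=0$ unless $n\le i<N+w$, and
$$\sum_{i\le n+w}\dim_kH_i(X\otimes_AQ)\le\kappa(v_n+\dots+v_{n+w}).$$
The homology of $G_{<n}\otimes_AQ$ vanishes in degrees at least $n+w$. So for $i>n+w$ we have
$$\dim_kH_i(X\otimes_AQ)=\dim_kH_i(G_{<N}\otimes_AQ)\le h_i+\dim_kH_{i+1}(G_{\ge N}\otimes_AQ).$$
Again by (\ref{filter}), the last terms add up, over all $i<N+w$, to at most $\kappa(v_N+\dots+v_{N+w})$. Combining these bounds with Proposition \ref{test} gives
\[\varepsilon\sum_{i=n}^{N-1}v_i\le\kappa(w+1)\ell^w(v_n+v_N)+\sum_{i=n}^{N+w}h_i.\qedhere\]
\end{proof}

\begin{thm}\label{two} Let $R$ be a local ring whose residue field has characteristic two. There is a real number $\gamma>1$, depending only on $R$, such that the following hold:
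\begin{enumerate}[(a)]
\item If $R$ is not Gorenstein then $\mu^i(R)\ge\gamma^i$ for all $i\gg0$.
\item If $M$ is a finitely generated $R$-module then either $\beta_i(M)=O(i^{c-1})$, or $\beta_i(M)\ge\gamma^i$ for all $i\gg0$.
\end{enumerate}
\end{thm}
\begin{proof} Let $C$ be as in Lemma \ref{window}, set $\theta=1+1/C$, and choose any $\gamma$ with $1<\gamma<\theta$. We apply Lemma \ref{window} to $A^*$ for (a) and to $\widetilde M$ for (b). In both cases its hypothesis holds for some $n_0\ge1$, by Lemma \ref{ratio} and Proposition \ref{model}. Put $S_N=\sum_{i=n_0}^{N-1}v_i$.

We first prove (a). Here $v_i=\mu^{i+e}(R)$, and $\sum h_i$ is finite by (ii) of Lemma \ref{order}(b). So there is a constant $B$ with $S_N-B\le Cv_N$ for all $N>n_0$. As $S_{N+1}=S_N+v_N$, this gives
$$S_{N+1}-B\ge\theta(S_N-B).$$
Since $R$ is not Gorenstein, $S_N>B$ for large $N$. Hence $v_N\ge(S_N-B)/C\ge\delta\theta^N$ for some $\delta>0$ and all $N\gg0$, which proves (a).

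Next we prove (b). Now $v_i=\beta_i(M)$, and $h_i=O(i^{c-1})$ by (\ref{filter}) and (i) of Lemma \ref{order}(b). So there is a constant $B>0$ such that, for $N>n_0$,
\begin{equation}\label{rec}
S_N\le C(v_N+BN^c),\qquad\text{and hence}\qquad S_{N+1}\ge\theta S_N-BN^c.
\end{equation}
Let $\rho_N=B\sum_{i\ge N}i^c\theta^{-i-1}$. By (\ref{rec}), the sequence $\theta^{-N}S_N-\rho_N$ is nondecreasing. If one of its terms is positive, then $S_N\ge\delta\theta^N$ for some $\delta>0$ and all $N\gg0$. The first inequality in (\ref{rec}) then gives $v_N\ge\gamma^N$ for all $N\gg0$.

Otherwise $S_N\le\theta^N\rho_N=O(N^c)$, and it remains to improve this to a bound on the individual terms. Fix $n\ge2n_0$, let $a=\lfloor n/2\rfloor$, and put $s_l=\sum_{|i-n|<l}v_i$. For $1\le l\le a$, apply Lemma \ref{window} to the pair $n-l<n+l$. This gives
$$s_l\le C(s_{l+1}-s_l)+B'l\,n^{c-1},\qquad\text{and so}\qquad s_l\le\theta^{-1}s_{l+1}+B'l\,n^{c-1},$$
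where $B'$ does not depend on $n$ or $l$. Iterating, we find that
$$v_n=s_1\le\theta^{-a}s_{a+1}+B'n^{c-1}\sum_{l\ge1}l\,\theta^{1-l}.$$
As $s_{a+1}\le S_{2n}=O(n^c)$, the first term tends to zero. Hence $v_n=O(n^{c-1})$.
\end{proof}

In other characteristics, the algebra $\n$ of Lemma \ref{absorb} must be regarded as a Lie superalgebra. Its odd part contributes factors $1+t^d$ to $u_\n$, so powers of two may appear in the denominator of $\varphi(1)$. We do not know a positive lower bound for these numbers, and the general case of Theorem \ref{two} remains open.

For graded domains, part (a) can be deduced in any characteristic from a theorem of Stanley \cite[Theorem 4.4]{S}: a Cohen-Macaulay graded domain is Gorenstein if and only if its Hilbert series $H$ satisfies $H(1/t)=\pm t^aH(t)$ for some integer $a$.

\begin{prop}\label{graded} Let $k$ be any field, and let $R$ be the localization at the homogeneous maximal ideal of a positively graded Cohen-Macaulay domain of finite type over $k$. If $R$ is not Gorenstein, then there exists $\gamma>1$ such that $\mu^i(R)\ge\gamma^i$ for all $i\gg0$.
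\end{prop}
\begin{proof} Let $d=\dim R$, and let $\overline R$ be the quotient of $R$ by a homogeneous system of parameters. Its Hilbert series is a polynomial $\eta$, of degree $s$ say, with $\eta(0)=1$. Let $\Omega_0$ be $\overline R^{\,*}$, shifted so that its Hilbert series is $\eta_0(t)=t^s\eta(1/t)$. By Stanley's theorem, $\eta_0\ne\eta$.

The rational function $\eta_0/\eta$ has absolute value one on the unit circle, and its Taylor series has integer coefficients and positive constant term. If it had no pole in the open unit disk, Parseval's identity would force it to equal $1$. So there is a complex number $\alpha$ with $0<|\alpha|<1$ at which $\eta_0$ vanishes to some order $r\ge0$ and $\eta$ vanishes to a larger order.

Let $\Omega_n$ be the $n$th syzygy in the minimal graded resolution of $\Omega_0$ over $\overline R$, and let $\eta_n$ be its Hilbert series. Then $\eta_n\equiv(-1)^n\eta_0$ modulo $\eta$. Moreover, $\Omega_n$ is generated by $\mu^{d+n}(R)$ elements of degrees at least $n$. Taking $r$th derivatives at $\alpha$, we obtain
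$$0<|\eta_0^{(r)}(\alpha)|=|\eta_n^{(r)}(\alpha)|\le\mu^{d+n}(R)\,\eta(1)\,\sup_{i\ge n}\,i^r|\alpha|^{i-r}.$$
Thus any $\gamma$ with $1<\gamma<1/|\alpha|$ has the required property.
\end{proof}

\end{document}
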